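# Convergence of a finite volume scheme to weak solutions of the compressible Navier–Stokes equations for γ > 9/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the implicit finite volume scheme of Feireisl, Lukáčová-Medviďová, Mizerová and She converges, along a subsequence, to a global weak solution of the periodic isentropic Navier–Stokes equations. The result holds for arbitrary finite-energy data, for γ > 9/8 in three dimensions and γ > 1 in two. We assume no bound on the numerical solutions and no regularity of the exact solution, and we add no artificial pressure. In three dimensions, unconditional convergence of a numerical scheme to weak solutions was previously known only for γ > 3.

## 1. Introduction

On the unit torus $\mathbb T^d$, $d=2,3$, consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u,
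\tag{1.1}
$$
where $p=a\rho^\gamma$, $a>0$, $\mu>0$ and $\mu+\lambda\ge0$.

**Previous results.** Global weak solutions exist for $\gamma>d/2$, by Lions [L] and Feireisl–Novotný–Petzeltová [FNP]. Two recent preprints lower the three-dimensional threshold: Hong–Peng–Zhu [HPZ] reach $\gamma>4/3$ on $\mathbb T^3$, and Liu–Zhang [LZ] reach $\gamma>9/8$ on $\mathbb R^3$.

Much less is known about numerical schemes.

- Karper [K] proved that a finite element–upwind scheme converges to a weak solution when $\gamma>3$. He traced this restriction to numerical diffusion and noted that it excludes the physical gases.
- Perrin–Saleh [PS] reached $\gamma>3/2$ for the stationary problem.
- Feireisl–Lukáčová-Medviďová [FL] and Feireisl–Lukáčová-Medviďová–Mizerová–She [FLMS] treated $1<\gamma<2$. Their limit is a dissipative measure-valued solution. It is identified only if a strong solution exists or, for smooth data, if the numerical densities stay bounded.
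- Feireisl–Lukáčová-Medviďová–She–Yuan [FLSY] proved convergence of a finite volume scheme to weak solutions of the heat-conducting system. They assume uniform pointwise bounds on the numerical solutions.

**What is new.** We prove unconditional convergence to weak solutions for $\gamma>9/8$ if $d=3$, and for $\gamma>1$ if $d=2$. This includes monatomic gases ($\gamma=5/3$) and air ($\gamma=7/5$). To our knowledge it is the first such result for the time-dependent three-dimensional equations with any $\gamma\le3$. It also gives existence on $\mathbb T^3$ for $9/8<\gamma\le4/3$, the periodic counterpart of [LZ]. We do not treat physical boundaries, or $\gamma\le9/8$ in three dimensions.

**Method and credit.** We start from the idea of [FLMS]: the dissipation of a diffusive upwind flux controls the jumps of the numerical solution, so the scheme generates a measure-valued solution. Instead of invoking weak–strong uniqueness, we show that this solution has neither concentrations nor oscillations.

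Concentrations are excluded with Serre's determinant method [Se]. The idea of capping the Hessian of the test potential comes from [HPZ]. The use of a projected determinant estimate, and the exponent $9/8$, come from [LZ]. We prove the versions we need, and use no result of these two preprints.

Two further difficulties are caused by the discretization.

1. Consistency errors destroy the determinant estimate below an intermediate scale $h^\theta$. We show that below this scale the numerical dissipation itself prevents concentration (§5.2).
2. Numerical diffusion puts a source that is merely bounded in $L^1$ into the renormalized continuity equation. We obtain Lions' effective flux identity despite this source, by a space-time Lipschitz truncation of the momentum potential (§7.3). Such truncations were used for the div–curl lemma in [CDM].

The last step is Feireisl's oscillation argument [F, FNP].

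## 2. The scheme and the theorem

Put $P(\rho)=a\rho^\gamma/(\gamma-1)$. The data satisfy $\rho_0\ge0$, $\int\rho_0>0$, $m_0=0$ on $\{\rho_0=0\}$, and
$$E_0=\int\Big(\frac{|m_0|^2}{2\rho_0}+P(\rho_0)\Big)<\infty .$$

A *finite-energy renormalized weak solution* is a pair $(\rho,u)$ with $0\le\rho\in L^\infty_tL^\gamma_x$, $\rho|u|^2\in L^\infty_tL^1_x$ and $u\in L^2_tH^1_x$ on bounded time intervals, such that:

1. (1.1) holds in distributions on $[0,\infty)\times\mathbb T^d$, with initial values $\rho_0,m_0$.
2. For $B\in C^1([0,\infty))$ with $B'$ compactly supported,
$$\partial_tB(\rho)+\operatorname{div}(B(\rho)u)+(\rho B'(\rho)-B(\rho))\operatorname{div}u=0$$
holds in the same sense, with initial value $B(\rho_0)$.
3. With $E(t)=\int(\frac12\rho|u|^2+P(\rho))$ and $0\le\zeta\in C_c^\infty([0,\infty))$,
$$-\int\zeta'E\,dt+\iint\zeta\big(\mu|\nabla u|^2+(\mu+\lambda)|\operatorname{div}u|^2\big)\le\zeta(0)E_0 .$$

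Divide $\mathbb T^d$ into cubes of side $h$. Let the time step satisfy $c_1h\le\tau\le c_2h$, and put $t_n=n\tau$. A grid function is constant on each cube, equals $f^n$ for $t\in(t_{n-1},t_n]$, and equals $f^0$ for $t\le0$. Define
$$\delta_if=f(\cdot+he_i)-f,\qquad \{f\}_i=f+\tfrac12\delta_if,\qquad f^{\rm old}=f(\cdot-\tau),$$
$$\partial_i^+f=\frac{\delta_if}h,\qquad \partial_i^-f=(\partial_i^+f)(\cdot-he_i),\qquad \partial_i^cf=\partial_i^-\{f\}_i,\qquad D_tf=\frac{f-f^{\rm old}}\tau .$$
With face velocities $v_i=\{u_i\}_i$, the diffusive upwind flux and its divergence are
$$F_i[f]=v_i\{f\}_i-\big(\tfrac12|v_i|+h^\varepsilon\big)\delta_if,\qquad \mathcal Lf=\sum_i\partial_i^-F_i[f].$$
The scheme of [FLMS], with $m=\rho u$, is
$$
\begin{aligned}
D_t\rho+\mathcal L\rho&=0,\\
D_tm+\mathcal Lm+\nabla^cp&=\mu\sum_i\partial_i^-\partial_i^+u+(\mu+\lambda)\nabla^c\operatorname{div}^cu .
\end{aligned}\tag{2.1}
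$$

We take discrete data with $0<\rho_h^0\to\rho_0$ in $L^\gamma$, $m_h^0\to m_0$ in $L^1$, and energies satisfying $\limsup E_h^0\le E_0$. By Jensen's inequality, the cell averages of $\rho_0+h$ and $m_0$ qualify.

**Theorem.** *Let $0<\varepsilon<1$, and assume one of the following:*

- *(i) $d\in\{2,3\}$ and $\gamma>d/2$;*
- *(ii) $d=3$, $\ 9/8<\gamma\le3/2$ and $\varepsilon<1/(4-2\gamma)$.*

*Then (2.1) has solutions $(\rho_h,u_h)$ with $\rho_h>0$. Every sequence of such solutions with $h\to0$ has a subsequence such that, on $Q=(0,T)\times\mathbb T^d$ for every $T$,*
$$\rho_h\to\rho\ \text{ in }L^\gamma(Q),\qquad (\rho_hu_h,\ \rho_hu_h\otimes u_h)\to(\rho u,\ \rho u\otimes u)\ \text{ in }L^1(Q),$$
*and $(u_h,\nabla^+u_h)\rightharpoonup(u,\nabla u)$ in $L^2(Q)$. The limit is a finite-energy renormalized weak solution.*

For $\gamma\le 3/2$ we have $2(\gamma-1)\le1/(4-2\gamma)$. So the whole range $0<\varepsilon<\min\{1,2(\gamma-1)\}$ used in [FLMS] is covered.

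Below, $h$ is small, and constants in $\lesssim$ may depend on $T$ but not on $h$. In §§3–6 we drop the index $h$ and take $T$ to be a multiple of $\tau$, increasing it by less than $\tau$ if necessary.

## 3. Stability

This section recalls the energy balance of [FLMS] in the form we need.

On a cell $K$, let $J=\sum_L|u_L-u_K|$, summed over the neighbours $L$ of $K$. With $x^\pm=\max(\pm x,0)$, put $\alpha_i=v_i^++h^\varepsilon$ and $\beta_i=v_i^-(\cdot-he_i)+h^\varepsilon$. Then
$$F_i[f]=\alpha_if-(\beta_if)(\cdot+he_i),\qquad |\alpha-\beta-u|\lesssim J,\qquad |\alpha|+|\beta|\lesssim1+|u|+J.\tag{3.1}$$
Thus $(\mathcal Lf)_K=\sum_L(k_{KL}f_K-k_{LK}f_L)$, where $hk_{KL}$ is the appropriate $\alpha_i$ or $\beta_i$ on $K$. Also $\mathcal L1=\operatorname{div}^cu$.

For a $C^1$ function $B$ of a scalar or vector $z$, write $B(z'|z)=B(z')-B(z)-B'(z)(z'-z)$. Since $(\mathcal Lz)_K=z_K\operatorname{div}^cu+\sum_Lk_{LK}(z_K-z_L)$, we have
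$$B'(z)(D_tz+\mathcal Lz)=D_tB(z)+\mathcal LB(z)+(B'(z)z-B(z))\operatorname{div}^cu+\mathcal D_B,\tag{3.2}$$
where
$$\mathcal D_B=\tau^{-1}B(z^{\rm old}|z)+\sum_Lk_{LK}B(z_L|z_K).$$

Apply this to $P(\rho)$ and to the 1-homogeneous function $B_0(\rho,m)=|m|^2/(2\rho)$, for which $B_0(z'|z)=\frac12\rho'|u'-u|^2$. This gives
$$D_tE_h+\int\big(\mu|\nabla^+u|^2+(\mu+\lambda)|\operatorname{div}^cu|^2+\mathcal D_P+\mathcal D_{B_0}\big)=0 .\tag{3.3}$$

*Solvability.* For given $u^n$, the matrix $I+\tau\mathcal L$ has nonpositive off-diagonal entries and column sums 1. It therefore determines $\rho^n>0$ continuously in $u^n$, and mass is conserved. The residual of the momentum equation, tested with $u^n$, equals the left side of (3.3). On a fixed grid this is positive for large $u^n$, so Brouwer's theorem gives a solution.

*Bounds.* Since $P(x|y)\gtrsim(x+y)^{\gamma-2}(x-y)^2$, (3.3) yields
$$\sup_t\int(\rho|u|^2+\rho^\gamma)+\iint\big(|\nabla^+u|^2+\mathcal D_P\big)\lesssim1,\tag{3.4}$$
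$$\iint\Big[(h^\varepsilon+|v_i|)\{\rho\}_i^{\gamma-2}|\delta_i\rho|^2+\big(h^\varepsilon\{\rho\}_i+|v_i|\rho_i^{\min}\big)|\delta_iu|^2\Big]\lesssim h,\tag{3.5}$$
$$\iint\Big[(\rho+\rho^{\rm old})^{\gamma-2}|\rho-\rho^{\rm old}|^2+\rho^{\rm old}|u-u^{\rm old}|^2\Big]\lesssim h,\tag{3.6}$$
where $\rho_i^{\min}=\min\{\rho,\rho(\cdot+he_i)\}$. In particular,
$$\iint\rho J^2\lesssim h^{1-\varepsilon},\qquad\text{and}\qquad \mathcal E:=\rho(1+|u|^2+J^2)\ \text{ satisfies }\iint\mathcal E\lesssim1.\tag{3.7}$$

Let $\hat u$ be the convolution of $u$ with the normalized indicator of $[-h/2,h/2]^d$. It is the piecewise multilinear interpolant of $u$. Hence $\|\nabla\hat u\|_2+h^{-1}\|u-\hat u\|_2\lesssim\|\nabla^+u\|_2$, and
$$|u_K-c|^2\lesssim h^{-d}\int_K|\hat u-c|^2\qquad\text{for every constant }c.\tag{3.8}$$
By mass conservation and (3.4), at each time $\rho\gtrsim1$ on a set of measure $\gtrsim1$. The Poincaré and Sobolev inequalities then show that $\Gamma(t):=\|\hat u(t)\|_{H^1}^2$ satisfies
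$$\int_0^T\Gamma\lesssim1,\qquad \|u(t)\|_6^2\lesssim\Gamma(t).\tag{3.9}$$

*Conservative form.* Let $M_0$ average over $(t-\tau,t)$, and let $M_i$ average over the segment $[x-he_i,x]$. Then $D_t=\partial_tM_0$ and $\partial_i^-=\partial_iM_i$. So (2.1) reads
$$\partial_tM_0\rho+\sum_i\partial_iM_iF_i[\rho]=0,\qquad
\partial_tM_0m+\sum_i\partial_iM_i\big(F_i[m]+\{p\}_ie_i\big)=\operatorname{div}\mathbb S,\tag{3.10}$$
where $\mathbb Se_i=M_i\big(\mu\partial_i^+u+(\mu+\lambda)\{\operatorname{div}^cu\}_ie_i\big)$ is bounded in $L^2(Q)$.

*A mollifier.* On $\mathbb R^n$ let $\omega=c_n\exp(-\sqrt{1+|x|^2})$ have integral 1. For periodic $f$ and $r\le1$, put $f_r=f*r^{-n}\omega(\cdot/r)$. Since $|\nabla\omega|\le\omega$, for $f\ge0$ we have
$$|\nabla f_r|\le f_r/r,\qquad f_r(x+z)\le e^{|z|/r}f_r(x),\qquad \|f_r\|_\infty\lesssim r^{-n}\|f\|_1.\tag{3.11}$$

## 4. A determinant inequality with capped Hessian

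Let $\mathbb T$ be a fixed product of $n$ circles, with $n=d$ or $n=d+1$. Denote its points by $X$, their last $d$ coordinates by $x$, and the projection onto these coordinates by $\Pi$.

For $\Lambda\ge2$, let $\mathcal K_\Lambda$ be the set of $\varphi\in C^\infty(\mathbb T)$ such that
$$H_\varphi:=I+D^2\varphi\ge0,\qquad \Pi H_\varphi\Pi\le\Lambda\Pi .$$
By periodicity, and uniformly in $\Lambda$,
$$\|\nabla\varphi\|_\infty+\|H_\varphi\|_1\lesssim1.\tag{4.1}$$

**Lemma 4.1.** *Let $A$ be a continuous symmetric matrix field with $A\ge\kappa\Pi$, where $\kappa\ge0$ is a continuous function. If $g\ge0$ has mean 1, then*
$$\int\min\{(g\det A)^{1/n},\ \Lambda\kappa\}\le\sup_{\varphi\in\mathcal K_\Lambda}\int A:H_\varphi .$$

*Proof.* By Fatou's lemma we may assume that $g$ is smooth and positive. The periodic Monge–Ampère equation $\det(I+D^2\varphi_0)=g$ then has a smooth solution with $I+D^2\varphi_0>0$ [Li].

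Put $\Phi_0=|X|^2/2+\varphi_0$, and form the envelope (in the spirit of Lasry–Lions [LL])
$$\Phi(X)=\sup_\nu\int\Big(\Phi_0(X+z)-\frac\Lambda2|z|^2\Big)d\nu(z).$$
The supremum is over finitely supported probability measures on the range of $\Pi$ with barycentre 0. Then $\Phi$ is convex, $\Phi\ge\Phi_0$, and $\Phi-|X|^2/2$ is bounded and periodic. Moreover, $w=\Phi-\Lambda|x|^2/2$ is the concave envelope in $x$ of $w_0=\Phi_0-\Lambda|x|^2/2$. Hence the mollifications of $\Phi-|X|^2/2$ belong to $\mathcal K_\Lambda$.

By Alexandrov's theorem, $\Phi$ has a second-order expansion at almost every $X$, with Hessian $H$. There are two cases.

If $\Phi(X)=\Phi_0(X)$, then $H\ge D^2\Phi_0$. The arithmetic–geometric mean inequality gives $A:H\ge n(g\det A)^{1/n}$.

If $\Phi(X)>\Phi_0(X)$, then $D_x^2w(X)$ is singular. Otherwise, let $\ell$ be the tangent affine function of $w$ in $x$. The convex sets $\{w>\ell-s\}$ shrink to the point as $s\downarrow0$. For small $s$, $\min(w,\ell-s)$ would then be a smaller concave majorant of $w_0$, which is impossible. Thus $\Lambda$ is an eigenvalue of $\Pi H\Pi$, and $A:H\ge\Lambda\kappa$.

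The singular part of $D^2\Phi$ is nonnegative. Letting the mollification parameter tend to zero proves the lemma. ∎

## 5. The kinetic energy does not concentrate

**Proposition 5.1.** *$\mathcal E$ is bounded in $L^{q_0}(Q)$ for some $q_0\in(1,2)$.*

By (3.7) and the inverse inequality for grid functions,
$$\|\rho J^2\|_{L^{q_0}(Q)}\lesssim h^{1-\varepsilon-(d+1)(1-1/q_0)}.$$
So only $\rho|u|^2$ needs attention. In case (i), (3.4) and (3.9) bound it in $L^\infty_tL^1_x\cap L^1_tL^s_x$ for some $s>1$; when $d=2$ we use Sobolev's inequality with a large exponent. Interpolation finishes that case.

For the rest of this section we assume (ii).

### 5.1. Large scales

Here $f_r$ denotes mollification in space.

**Lemma 5.2.** *For $h\le r\le1$ and $K>0$,*
$$\iint_{\{\rho_r\ge K\}}\rho|u|^2\lesssim\log\frac2r\,\Big[r^{-11/4}K^{-\gamma-1/4}+\Big(\frac hr+h^{1-\varepsilon}\Big)r^{-3}K^{-\gamma}\Big].$$

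*Proof.* **Step 1: a good moving frame.** For $|W|\le1$ put $\mathbb S_W(y)=\int_0^T\mathbb S(t,y+tW)\,dt$. As in velocity averaging [GLPS], Plancherel's theorem in $t$ gives, for $k\in\mathbb Z^3\setminus\{0\}$,
$$\int_{|W|\le1}\Big|\int_0^T\widehat{\mathbb S}(t,k)e^{2\pi itk\cdot W}dt\Big|^2dW\lesssim|k|^{-1}\int_0^T|\widehat{\mathbb S}(t,k)|^2dt .$$
We may therefore fix $W$ with $\|\mathbb S_W\|_{\dot H^{1/2}}\lesssim1$. Put $w=u-W$ and
$$A(y)=\int_0^T\big[\rho w\otimes w+(1+p+\rho J^2)I\big]_r(t,y+tW)\,dt .$$

**Step 2: testing the scheme.** We claim that for $\varphi\in\mathcal K_\Lambda$ on $\mathbb T^3$,
$$\int A:H_\varphi\lesssim\log^{1/2}(2/r)+\Lambda\,(h/r+h^{1-\varepsilon}).\tag{5.1}$$

Let $V=(\nabla\varphi)_r$ and $H=I+\nabla V$. Then $0\le H\le\Lambda I$, and
$$\|V\|_\infty+\|\nabla V\|_1\lesssim1,\qquad\|\nabla V\|_\infty\lesssim1/r,\qquad\|\nabla^2V\|_\infty\lesssim\Lambda/r.$$
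Thus $\|V(\cdot+z)-V\|_2^2\lesssim\min\{|z|^2/r,|z|,1\}$. Integrating against $|z|^{-4}dz$ gives $\|V\|^2_{\dot H^{1/2}}\lesssim\log(2/r)$.

The function $f=\rho w$ satisfies $D_tf+\mathcal Lf+\nabla^cp=\operatorname{div}\mathbb S$. Multiply by $V(x-tW)$, integrate over $Q$, and move the differences onto $V$. The terms at $t=0$ and $t=T$ are $O(1)$. By (3.1),
$$\int\mathcal Lf\cdot V=-\sum_i\int f\cdot(\alpha_i\partial_i^+V-\beta_i\partial_i^-V).$$
Each difference quotient of $V(x-tW)$ differs from the corresponding derivative by $O(h\Lambda/r)$. With $\vartheta=\alpha-\beta-u$, and using (3.7), we obtain
$$\iint\big[\rho\,w\cdot(\nabla V)(w+\vartheta)+p\operatorname{div}V\big]=\int\mathbb S_W:\nabla V+O(1+h\Lambda/r).$$
On the left, $V$ is evaluated at $x-tW$. The viscous term is $O(\log^{1/2}(2/r))$.

Replacing $\nabla V$ by $H$ on the left costs $O(1)$. Moreover,
$$w\cdot H\vartheta\ge-\tfrac12w\cdot Hw-C\Lambda J^2,\qquad\iint\rho J^2\lesssim h^{1-\varepsilon},\qquad\int\operatorname{tr}H=3 .$$
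This proves (5.1).

**Step 3: residence time.** Define
$$\xi=\operatorname{tr}A,\qquad\kappa(y)=\int_0^Tp_r(t,y+tW)\,dt,\qquad\Theta=K^{-\gamma}\kappa,$$
$$G(y)=\int_0^T\big[(\rho|u|^2)_r\mathbf 1_{\{\rho_r\ge K\}}\big](t,y+tW)\,dt .$$
We have $A\ge\kappa I$, $\det A\ge\xi\kappa^2/3$ and $\xi\gtrsim\int_0^T\mathcal E_r(t,y+tW)\,dt$. Since $p_r\ge a\rho_r^\gamma$ and $(\rho|u|^2)_r\lesssim r^{-3}$,
$$G\lesssim\min\{\xi,\ r^{-3}\Theta\}.\tag{5.2}$$
We claim that
$$G(y)>0\quad\Longrightarrow\quad\xi(y)\Theta(y)\gtrsim Kr^2.\tag{5.3}$$

The mass equation, (3.1) and (3.11) give $|D_t\rho_r|\lesssim r^{-1}(\rho_r\mathcal E_r)^{1/2}$. Hence
$$|D_t\sqrt{\rho_r}|+|\nabla\sqrt{\rho_r}|\lesssim r^{-1}\mathcal E_r^{1/2}.$$
For $1\le n\le T/\tau$ put $z_n=\rho_r^n(y+t_nW)^{1/2}$ and $a_n=\mathcal E_r^n(y+t_nW)$. As $\tau\lesssim r$, (3.11) yields
$$|z_n-z_{n-1}|\lesssim(\tau/r)\,a_n^{1/2},\qquad\tau\sum_na_n\lesssim\xi .$$

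If $G(y)>0$, then $z_{n_0}^2\gtrsim K$ for some $n_0$. Let $\mathcal I$ be the maximal interval of indices containing $n_0$ on which $z_n\ge z_{n_0}/2$. Then $\tau|\mathcal I|\lesssim\Theta$.

If $\mathcal I$ contains all indices, then $\Theta\gtrsim1$ and $\xi\gtrsim K$. Otherwise, sum the increments from $n_0$ to an index adjacent to $\mathcal I$. The Cauchy–Schwarz inequality gives $K^{1/2}\lesssim r^{-1}(\Theta\xi)^{1/2}$. This proves (5.3).

**Step 4: conclusion.** By (5.2) and (5.3), where $G>0$,
$$G\lesssim\xi^{1/4}(r^{-3}\Theta)^{3/4}=r^{-9/4}\xi^{1/2}\Theta\,(\xi\Theta)^{-1/4}\lesssim r^{-11/4}K^{-\gamma-1/4}(\det A)^{1/2}.$$
Also $\kappa\gtrsim r^3K^\gamma G$. We may assume $\mathcal G:=\int G>0$. Apply Lemma 4.1 and (5.1) with $g=G/\mathcal G$ and $\Lambda=4/(h/r+h^{1-\varepsilon})$:
$$\min\big\{(r^{11/4}K^{\gamma+1/4}\mathcal G)^{2/3},\ \Lambda r^3K^\gamma\mathcal G\big\}\lesssim\log^{1/2}(2/r).$$
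So $\mathcal G$ obeys the asserted bound.

Finally, $\mathcal G=\iint\rho|u|^2(\mathbf 1_{\{\rho_r\ge K\}})_r$. By (3.11), the last factor is $\gtrsim1$ where $\rho_r\ge3K$. Replacing $K$ by $K/3$ completes the proof. ∎

### 5.2. Small scales, and proof of Proposition 5.1

By (ii) we can choose $\theta$ with
$$\max\Big\{\varepsilon,\ \frac12,\ \frac2{4\gamma-1}\Big\}<\theta<\frac1{4-2\gamma},\qquad\text{and we put }R=h^\theta.\tag{5.4}$$
The inequality $2/(4\gamma-1)<1/(4-2\gamma)$ is equivalent to $\gamma>9/8$.

For $r\ge R$ we have $h/r+h^{1-\varepsilon}\le2r^{1/\theta-1}$. Both $2\gamma-9/4$ and $1/\theta+2\gamma-4$ are positive. So for small $\sigma>0$, Lemma 5.2 gives $\delta_1>0$ with
$$\iint_{\{\rho_r\ge r^{\sigma-2}\}}\rho|u|^2\lesssim r^{\delta_1}\qquad(R\le r\le1).\tag{5.5}$$
Since $\theta(\gamma-\frac14)>\frac12$, we can fix $\sigma$, and then $\eta\in(0,1)$, so small that also
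$$\eta<\theta\sigma,\qquad\theta\Big(\frac34+(\gamma-1)\Big(1-\frac\sigma2\Big)\Big)>\frac{1+\eta}2.\tag{5.6}$$

Fix a direction $i$ and a large number $U$, and let
$$\Sigma=\{U\le|u_i|=\max_j|u_j|<2U\}.$$
We shall prove that, for some $\delta>0$ independent of $h$ and $U$,
$$\iint_\Sigma\rho|u|^2\lesssim U^{-\delta}.\tag{5.7}$$
Summing over $i$ and dyadic $U$ then bounds $\iint\rho|u|^{2+\delta/2}$. Together with the $L^\gamma$ bound on $\rho$, Hölder's inequality gives Proposition 5.1.

**Step 1: discarding bad times and heavy balls.** The times with $\Gamma(t)>U^\eta$ contribute $O(U^{-\eta})$ to (5.7). At the other times $|u|\lesssim h^{-1/2}U^{1/2}$, so we may assume $U\lesssim h^{-1}$. Any positive power of $h$ is now an acceptable bound.

Let $s$ be the smallest number $2^jR$, $j\ge0$, with $s\ge U^{-1/2}$. Then $s\lesssim U^{-1/2}$. Put
$$\Omega_0=\{(t,x):\ \Gamma(t)\le U^\eta,\ \ \rho_r(t,x)<r^{\sigma-2}\text{ for }r=R,2R,\dots,s\}.$$
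By (5.5), the complement of $\Omega_0$ contributes $O(U^{-\eta}+s^{\delta_1})$.

**Step 2: discarding large local means.** Let $\bar u_r(x)$ be the mean of $\hat u$ over $B_r(x)$, and put
$$N_r(x)=r^{-1}\int_{B_{10r}(x)}|\nabla\hat u|^2.$$
For $r=R,2R,\dots,s$ and each time, the measure $\rho\mathbf 1_{\Omega_0}dx$ gives mass $\lesssim r^{1+\sigma}$ to every ball of radius $10r$. Fubini's theorem yields $\iint_{\Omega_0}\rho N_r\lesssim r^\sigma$.

By Poincaré's inequality, $|\bar u_r-\bar u_{2r}|^2\lesssim N_r$. Summing the norms over $r$ gives
$$\iint_{\Omega_0}\rho|\bar u_R-\bar u_s|^2\lesssim s^\sigma .$$
On $\Omega_0$ we have $|\bar u_s|\lesssim s^{-1/2}\Gamma^{1/2}\le U^{3/4}$, so $|\bar u_s|\le U/8$. Define
$$\Omega_1=\Omega_0\cap\{|\bar u_R|\le U/4,\ N_R\le h^\eta U^2\}.$$
Chebyshev's inequality gives
$$U^2\iint_{\Omega_0\setminus\Omega_1}\rho\lesssim s^\sigma+h^{\theta\sigma-\eta},$$
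which is acceptable.

**Step 3: moderate densities.** Put $K=R^{\sigma-2}$. On $\Sigma\cap\Omega_1$ we have $|u-\bar u_R|\ge3U/4$. The part of this set where $\rho\le2K$ therefore contributes at most
$$CK\iint|u-\bar u_R|^2\lesssim KR^2=R^\sigma .$$

**Step 4: the fast region is thin in direction $i$.** Let $\chi$ be Lipschitz, with $0\le\chi\le1$, $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Put
$$f=(\rho-K)^+\chi(|u_i|/U).$$
It remains to bound $U^2\iint_{\Omega_1}f$. We first show that
$$\int_0^R|u(x+\ell e_i)-\bar u_R(x)|^2d\ell\lesssim h^{-\eta/2}RN_R(x).\tag{5.8}$$

Write $c=\bar u_R(x)$. By (3.8), the left side is at most $Ch^{-2}$ times the integral of $|\hat u-c|^2$ over a tube of cross-section $h\times h$. This tube lies in the cube of side $4R$ centred at $x$. On a slice $S$ of the cube orthogonal to $e_i$, Hölder's inequality and the two-dimensional Sobolev inequality with exponent $8/\eta$ give
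$$h^{-2}\int_{S\cap\rm tube}|\hat u-c|^2\lesssim(R/h)^{\eta/2}\int_S\big(|\nabla\hat u|^2+R^{-2}|\hat u-c|^2\big).$$
Integrating over slices and applying Poincaré's inequality on the cube proves (5.8).

On $\Omega_1$ we have $RN_R\lesssim\min\{Rh^\eta U^2,h^{-\eta}\}$. By (5.8), for small $h$, the set of $\ell\in[0,R]$ with $|u_i(x+\ell e_i)|>U/2$ has measure less than
$$L:=\min\{R,\ h^{-2\eta}U^{-2}\}.$$
So $f$ vanishes somewhere on $[x,x+Le_i]$, and $f(x)$ is bounded by its variation on that segment. Integration gives
$$U^2\iint_{\Omega_1}f\le\frac{LU^2}h\iint|\delta_if|.\tag{5.9}$$

**Step 5: using the numerical dissipation.** Where $|\delta_iu|\ge U/4$, we have $|\delta_if|\lesssim U^{-2}\{\rho\}_i|\delta_iu|^2$. By (3.5), this region contributes $O(Lh^{-\varepsilon})=O(h^{\theta-\varepsilon})$ to (5.9).

Let $Z$ be the rest of $\{\delta_if\ne0\}$. On $Z$, both adjacent values of $|u_i|$ exceed $U/4$, and so does $|v_i|$. In particular $\iint_Z\{\rho\}_i\lesssim U^{-2}$. Moreover,
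$$|\delta_if|\lesssim|\delta_i\rho|\,\mathbf 1_{\{\{\rho\}_i\ge K/2\}}+U^{-1}\rho_i^{\min}|\delta_iu| .$$
The Cauchy–Schwarz inequality and the terms containing $|v_i|$ in (3.5) give
$$\iint_Z|\delta_if|\lesssim h^{1/2}U^{-3/2}\big(K^{(1-\gamma)/2}+U^{-1}\big).$$
Since $L\le R$ and $L\le R^{3/4}h^{-\eta/2}U^{-1/2}$, the contribution of $Z$ to (5.9) is
$$\lesssim h^{-(1+\eta)/2}R^{3/4+(\gamma-1)(1-\sigma/2)}+h^{\theta-1/2}.$$
By (5.4) and (5.6), all these contributions are positive powers of $h$. This proves (5.7), and with it Proposition 5.1. ∎

## 6. The pressure does not concentrate

**Proposition 6.1.** *There is $\delta>0$ such that $\iint\rho^{\gamma+\delta}\lesssim1$.*

*Proof.* In this proof, set $\rho,m,p,\mathcal E$ and all fluxes equal to zero outside $(0,T]$. Then extend them periodically in time, with a fixed period larger than $T+\tau$. Equations (3.10) acquire the sources
$$\tau^{-1}\big(f^0\mathbf 1_{(0,\tau]}-f(T)\mathbf 1_{(T,T+\tau]}\big),\qquad f=\rho,\ m,$$
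which are bounded in $L^1$.

Let $\sharp$ denote space-time mollification with $\omega$ at scale $h$. We obtain
$$\partial_t\varrho+\operatorname{div}j=s_0,\qquad\partial_t\tilde m+\operatorname{div}(\mathcal P+\mathcal N)=s_1,\qquad\|s_0\|_1+\|s_1\|_1\lesssim1 .$$
Here $\varrho=(M_0\rho)^\sharp$, $\tilde m=(M_0m)^\sharp$, $j_i=(M_iF_i[\rho])^\sharp$ and $\mathcal P=\operatorname{diag}\big((M_i\{p\}_i)^\sharp\big)$. The tensor $\mathcal N$ contains the convective and viscous fluxes.

By (3.1), (3.11) and $\tau\approx h$,
$$\varrho\approx\rho^\sharp\gtrsim\rho,\qquad\mathcal P\gtrsim p^\sharp I\gtrsim pI,\qquad|j|^2+|\tilde m|^2\lesssim\varrho\,\mathcal E^\sharp .$$
By Proposition 5.1, $\mathcal N$ and $\mathcal E^\sharp$ are bounded in $L^{q_0}$.

Take $\varphi\in\mathcal K_\Lambda$ on the space-time torus. Write $H=H_\varphi$, with spatial block $H_x$. Test the two equations with $\partial_t\varphi$ and $\nabla_x\varphi$, and add. By (4.1),
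$$\int\Big[\varrho H_{00}+\sum_i(j+\tilde m)_iH_{0i}+(\mathcal P+\mathcal N):H_x\Big]\lesssim1 .$$
Since $H_{0i}^2\le H_{00}H_{ii}$, Young's inequality gives
$$\int\big[\tfrac12\varrho H_{00}+\mathcal P:H_x\big]\lesssim1+\int(|\mathcal N|+\mathcal E^\sharp)\operatorname{tr}H_x\lesssim\Lambda^{1/q_0}.$$
The last step uses $\|\operatorname{tr}H_x\|_1\lesssim1$ and $\operatorname{tr}H_x\le d\Lambda$.

For large $k$, let $I_k=\iint_{\{\rho>k\}}p\lesssim1$, and assume $I_k>0$. Apply Lemma 4.1 with $A=\operatorname{diag}(\varrho/2,\mathcal P)$, $\kappa=c\,p^\sharp$, $\Lambda=k^{1/(d+1)}$, and $g$ proportional to $p\mathbf 1_{\{\rho>k\}}$.

On $\{\rho>k\}$ we have $g\gtrsim p$ and $\det A\gtrsim kp^d$. Hence $\Lambda I_k\lesssim\Lambda^{1/q_0}$. So $I_k$ decays like a power of $k$, which proves the proposition. ∎

## 7. Passage to the limit

We restore the index $h$ and pass to subsequences without comment. Bars now denote weak limits. We write $\rho,u,m$ for the weak limits of $\rho_h,u_h,m_h$.

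Fix $q\in(1,\frac{2\gamma}{\gamma+1})$ such that $\mathcal E_h$ and $p_h$ are bounded in a Lebesgue space of exponent greater than $q$.

For $k\in\mathbb N$ put $b_k(z)=k\,b(z/k)$, where $b$ is smooth and concave, $b(z)=z$ on $[0,1]$, and $b=2$ on $[3,\infty)$. Since $|b_k''|\lesssim k^{1-\gamma}P''$, (3.2) and (3.4) give
$$
\begin{gathered}
\partial_tM_0b_k(\rho_h)+\sum_i\partial_iM_iF_i[b_k(\rho_h)]=\big(b_k(\rho_h)-\rho_hb_k'(\rho_h)\big)\operatorname{div}^cu_h-\mathcal D_{b_k},\\
\|\mathcal D_{b_k}\|_{L^1(Q)}\lesssim k^{1-\gamma}.
\end{gathered}\tag{7.1}
$$

### 7.1. Consistency

By (3.4)–(3.6), the differences $\delta_i\rho_h$, $\delta_iu_h$, $\rho_h-\rho_h^{\rm old}$ and $m_h-m_h^{\rm old}$ tend to zero in measure. For $f_h\in\{\rho_h,m_h,b_k(\rho_h)\}$, it follows that
$$M_0f_h-f_h,\qquad M_iF_i[f_h]-f_hu_{h,i},\qquad M_i\{p_h\}_i-p_h\tag{7.2}$$
tend to zero in measure. By the choice of $q$, they tend to zero in $L^q(Q)$.

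Call a sequence *negligible* if it is a finite sum of terms $(M-1)g_h$, where $g_h$ is bounded in $L^2(Q)$ and $M$ is an average of spatial translations of length $O(h)$. Moving $M-1$ onto the other factor shows that a negligible sequence tends weakly to zero, also after multiplication by $b_k(\rho_h)$. The operators $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$ preserve negligibility.

Both $\partial_i\hat u_h$ and $\partial_i^cu_h$ are averages of translations of $\partial_i^+u_h$. So $\operatorname{div}^cu_h-\operatorname{div}\hat u_h$ is negligible, and (3.10) becomes
$$\partial_tM_0m_h+\operatorname{div}(m_h\otimes u_h)+\nabla p_h=\mu\Delta\hat u_h+(\mu+\lambda)\nabla\operatorname{div}\hat u_h+\operatorname{div}Z_h.\tag{7.3}$$
Here $Z_h$ is the sum of a negligible sequence and a sequence tending to zero in $L^q$.

### 7.2. The velocity

For $f_h$ as in (7.2), $\partial_tM_0f_h$ is bounded in $L^1_tW^{-1,1}_x$. By the Aubin–Lions–Simon lemma [Si], $f_h$ converges strongly in $L^q_tW^{-1,q}_x$. Consequently
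$$\overline{fg}=\bar f\,\bar g\tag{7.4}$$
whenever $g_h$ is bounded in $L^\infty$ and $\lim_{z\to0}\limsup_h\|g_h(t,x+z)-g_h(t,x)\|_{L^1(Q)}=0$. To see this, mollify $g_h$ in space and then remove the mollification.

In particular, (7.4) applies to $g_h=g(u_h)$ with $g$ bounded and Lipschitz. Let $\mathcal V_{t,x}$ be the Young measure of $u_h$, and let $v^N$ be the radial truncation of $v\in\mathbb R^d$ at height $N$. Then
$$m_hg(u_h)\rightharpoonup m\langle\mathcal V,g\rangle,\qquad\rho_hu_h^Ng(u_h)\rightharpoonup\rho\langle\mathcal V,v^Ng\rangle .$$
The two sequences differ by $O(1/N)$ in $L^1$. Hence $m\langle\mathcal V,g\rangle=\rho\langle\mathcal V,vg\rangle$ almost everywhere. Taking $g=1$ gives $m=\rho u$. Varying $g$ then gives $\mathcal V=\delta_u$ on $\{\rho>0\}$. Thus
$$u_h\to u\ \text{ in measure on }\{\rho>0\},\qquad\rho_h\to0\ \text{ in }L^1(\{\rho=0\}).\tag{7.5}$$

Let $v(t,x)$ be smooth. By (7.5), the equi-integrable sequence $(\rho_h|u_h-v|^2)^q$ differs from $\rho_h^q|u-v|^{2q}$ by a sequence tending to zero in measure. Restricting to $\{|u|\le N\}$ and letting $N\to\infty$, we obtain
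$$\iint(\rho_h|u_h-v|^2)^q\to\iint\overline{\rho^q}\,|u-v|^{2q}.$$
Taking $v=0$ shows that $u\in L^{2q}(\overline{\rho^q}\,dx\,dt)$. Smooth fields are dense in this space. So there are smooth $v^{(n)}$ with
$$v^{(n)}\to u\ \text{ a.e. on }\{\rho>0\},\qquad\lim_n\limsup_h\|m_h\otimes(u_h-v^{(n)})\|_{L^q}=0.\tag{7.6}$$

### 7.3. The effective viscous flux

Fix $k$. For a sequence $g_h$ bounded in $L^q$, put
$$\mathcal C(g)=\overline{b_k(\rho)g}-\bar b_k\,\bar g,\qquad\text{where }\bar b_k=\overline{b_k(\rho)} .$$
Then $\|\mathcal C(g)\|_1\le4k\limsup\|g_h\|_1$, and $\mathcal C(g)=0$ on $\{\rho=0\}$.

**Lemma 7.1.** *$\mathcal C(p)=(2\mu+\lambda)\,\mathcal C(\operatorname{div}^cu)$ almost everywhere.*

*Proof.* Let $\psi_h=\Delta^{-1}\operatorname{div}M_0m_h$. Summing over repeated indices, we have $\partial_j\psi_h=\mathcal R_{ij}M_0m_{h,i}$, and by (7.3),
$$\partial_t\psi_h=-\mathcal R_{ij}(m_{h,i}u_{h,j})-p_h+\int p_h\,dx+(2\mu+\lambda)\operatorname{div}\hat u_h+\mathcal R_{ij}Z_{h,ij}.\tag{7.7}$$
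So $\psi_h$ is bounded in $W^{1,q}(Q)$, in space and time jointly.

We use the Lipschitz truncation theorem [FJM, Proposition A.1] on the box $(0,T)\times(0,1)^d$. For each $N$ it gives functions $\psi_h^N$ with
$$\|\nabla_{t,x}\psi_h^N\|_\infty\lesssim N,\qquad|\{\psi_h^N\ne\psi_h\}|\lesssim N^{-q}.$$
In particular $\|\nabla_{t,x}(\psi_h^N-\psi_h)\|_1\lesssim N^{1-q}$. After subtracting constants, $\psi_h^N\to\psi^N$ uniformly as $h\to0$.

By (7.1), the field $Y_h=\big(M_0b_k(\rho_h),(M_iF_i[b_k(\rho_h)])_i\big)$ has space-time divergence bounded in $L^1$. For a test function $\zeta$ supported in the box,
$$\iint\zeta\,Y_h\cdot\nabla_{t,x}(\psi_h^N-\psi^N)=-\iint(\psi_h^N-\psi^N)\operatorname{div}_{t,x}(\zeta Y_h)\to0 .$$
By (7.2) and (7.5), $Y_h-b_k(\rho_h)(1,u)\to0$ in $L^1$. Hence $(1,u)\cdot\mathcal C(\nabla_{t,x}\psi^N)=0$ almost everywhere.

As $N\to\infty$, these covariances converge to $\mathcal C(\nabla_{t,x}\psi)$ in $L^1$, hence almost everywhere along a subsequence. Therefore
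$$\mathcal C(\partial_t\psi)+u_j\,\mathcal C(\mathcal R_{ij}m_i)=0\quad\text{a.e.}\tag{7.8}$$
No integrability of $u\cdot\nabla\psi$ is needed here.

For smooth $v$, the commutator $[\mathcal R_{ij},v_j]$ has order $-1$, so it maps $W^{-1,q}$ boundedly into $L^q$. Applied to $m_{h,i}$, it gives a strongly convergent sequence. Thus $\mathcal C(\mathcal R_{ij}(m_iv_j))=v_j\,\mathcal C(\mathcal R_{ij}m_i)$. By (7.6) and the $L^q$ boundedness of $\mathcal R_{ij}$,
$$\mathcal C(\mathcal R_{ij}(m_iu_j))=u_j\,\mathcal C(\mathcal R_{ij}m_i).\tag{7.9}$$

Finally, $\mathcal C(\int p\,dx)=0$ by (7.4). By §7.1, $\mathcal C(\mathcal R_{ij}Z_{ij})=0$ and $\mathcal C(\operatorname{div}\hat u)=\mathcal C(\operatorname{div}^cu)$. Inserting (7.7) and (7.9) into (7.8) proves the lemma. ∎

### 7.4. Strong convergence of the density

We follow [F, FNP], keeping track of the additional source in (7.1).

**Oscillation bound.** We have
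$$(p(\rho_h)-p(\rho))(b_k(\rho_h)-b_k(\rho))\ge a|b_k(\rho_h)-b_k(\rho)|^{\gamma+1}.$$
The left side converges weakly to $\mathcal C(p)+(\bar p-p(\rho))(\bar b_k-b_k(\rho))$. The last product is nonpositive, because $p$ is convex and $b_k$ is concave. Hence $\mathcal C(p)\ge0$. By Lemma 7.1,
$$\limsup_h\|b_k(\rho_h)-b_k(\rho)\|_{\gamma+1}^{\gamma+1}\lesssim\iint\mathcal C(\operatorname{div}^cu)\lesssim\limsup_h\|b_k(\rho_h)-b_k(\rho)\|_2,$$
with constants independent of $k$. Therefore
$$\sup_k\limsup_h\|b_k(\rho_h)-b_k(\rho)\|_{L^{\gamma+1}(Q)}<\infty.\tag{7.10}$$
Both $\bar b_k$ and $b_k(\rho)$ tend to $\rho$ in $L^1$. Since $\gamma+1>2$, interpolation gives
$$\|\bar b_k-b_k(\rho)\|_{L^2(Q)}\to0.\tag{7.11}$$

**The limit is renormalized.** Letting $h\to0$ in (7.1) gives
$$\partial_t\bar b_k+\operatorname{div}(\bar b_ku)=g_k+\mathfrak m_k,\qquad g_k=\overline{(b_k(\rho)-\rho b_k'(\rho))\operatorname{div}^cu},$$
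where $\mathfrak m_k$ is a measure of mass $O(k^{1-\gamma})$. The equation holds across $t=0$ if we set $\bar b_k=b_k(\rho_0)$, $u=0$ and $g_k=0$ for $t<0$.

Let $B\in C^1$ with $B'$ supported in $[0,N]$. Mollify the equation in space and time, and apply the chain rule. Remove the time mollification first. Then remove the space mollification by the DiPerna–Lions commutator lemma [DL], which applies because $\bar b_k\in L^\infty$ and $u\in L^2_tH^1_x$. We obtain
$$\partial_tB(\bar b_k)+\operatorname{div}(B(\bar b_k)u)+\big(\bar b_kB'(\bar b_k)-B(\bar b_k)\big)\operatorname{div}u=B'(\bar b_k)g_k+\mathfrak m_k',$$
where $\mathfrak m_k'$ has mass $O(\|B'\|_\infty k^{1-\gamma})$.

Now $0\le b_k(\rho_h)-\rho_hb_k'(\rho_h)\le b_k(\rho_h)\mathbf 1_{\{\rho_h>k\}}$. The last function has $L^1$ norm $O(k^{1-\gamma})$. By (7.10), the upper limit as $h\to0$ of its $L^{\gamma+1}$ norm on $\{\bar b_k\le N\}$ is bounded independently of $k$. Interpolation and the Cauchy–Schwarz inequality give $B'(\bar b_k)g_k\to0$ in $L^1$.

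Letting $k\to\infty$ proves the renormalized equation for $(\rho,u)$, including its initial value.

**Entropy comparison.** Put $L_k(z)=z\int_1^zb_k(s)s^{-2}ds$. This function is convex, equals $z\log z$ for $z\le k$, is affine for $z\ge3k$, and satisfies $zL_k'-L_k=b_k$. By (3.2),
$$\int M_0L_k(\rho_h)(t)+\int_0^t\!\!\int b_k(\rho_h)\operatorname{div}^cu_h\le\int L_k(\rho_h^0).$$

For the limit, apply the renormalized equation to $L_k(z+s)$ minus its linear part at infinity, and let $s\downarrow0$. Together with mass conservation, this gives for almost every $t$
$$\int L_k(\rho)(t)+\int_0^t\!\!\int b_k(\rho)\operatorname{div}u=\int L_k(\rho_0).$$
Subtract, integrate in $t$, and use $\mathcal C(\operatorname{div}^cu)\ge0$:
$$\limsup_h\iint\big(L_k(\rho_h)-L_k(\rho)\big)\le T\,\|b_k(\rho)-\bar b_k\|_2\,\|\operatorname{div}u\|_2 .$$

Let $k\to\infty$, using (7.11) and $0\le z\log z-L_k(z)\le z\log z\,\mathbf 1_{\{z>k\}}$. This gives
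$$\limsup_h\iint\rho_h\log\rho_h\le\iint\rho\log\rho .$$
By strict convexity, the Young measure of $\rho_h$ is a Dirac mass. Hence $\rho_h\to\rho$ in measure.

### 7.5. End of the proof

By (7.5) and §7.4, the sequences $p_h$, $m_h$ and $m_h\otimes u_h$ converge in measure to $p(\rho)$, $\rho u$ and $\rho u\otimes u$. Propositions 5.1 and 6.1 upgrade this to the strong convergences in the theorem. The weak convergence of $(u_h,\nabla^+u_h)$ follows from (3.4) and (3.9).

At $t=0$ we have $M_0\rho_h=\rho_h^0$ and $M_0m_h=m_h^0$. Passing to the limit in (3.10) and (7.3) therefore gives (1.1) with its initial values.

Finally, $E_h\to E$ in $L^1(0,T)$. So (3.3) and weak lower semicontinuity give the energy inequality. A diagonal argument in $T$ completes the proof. ∎
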